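# Steiner Point Removal with Sublogarithmic Distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted graph with $k$ terminals has a minor on the terminals alone that preserves all terminal distances up to a factor $O(\log^{15/16}k)$. The best previous bound was $O(\log k)$, and the best lower bound is $\Omega(\sqrt{\log k})$.

## 1. Introduction

Elkin, Filtser and Neiman [EFN] study simplifications of a metric whose loss depends only on the number $k$ of terminals. A basic question of this kind, which their transformations do not reach, is *Steiner point removal*. Given a connected graph $G$ with positive edge lengths and a set $K$ of $k\ge2$ terminals, find a minor $G'$ on vertex set $K$ that approximates $d_G$. An edge $st$ of $G'$ gets length $d_G(s,t)$.

Gupta [Gup] introduced the problem and obtained distortion 8 for trees. Constant distortion is known for every proper minor-closed class [CCL+]. For general graphs the upper bound went from $O(\log^5k)$ [KKN] to $O(\log^2k)$ [Che] to Filtser's $O(\log k)$ [Fil], where it has stood since 2018. Chen and Tan [CT] proved the lower bound $\Omega(\sqrt{\log k/\log\log k})$, which Chandrasekaran, Chekuri, Chen and Zhu [CCCZ] recently improved to $\Omega(\sqrt{\log k})$.

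The related 0-extension problem had a similar gap, and its linear relaxations turned out to have integrality gap $\log^{1-o(1)}k$ [CZ]. We show that Steiner point removal behaves differently.

**Theorem 1.** Every $(G,K)$ has a minor $G'$ on $K$ such that, for all $s,t\in K$,
$$d_G(s,t)\le d_{G'}(s,t)\le O(\log^{15/16}k)\,d_G(s,t).$$

The theorem is existential, and it does not close the gap to the lower bound.

**Overview.** A random Voronoi partition pays $\log k$ for a union bound over polynomially many paths. If only $2^{O(h)}$ relevant paths pass near any point, the local lemma reduces this to $O(h)$ (Sections 4 and 5).

To reach that situation we reroute. Vertices are led to separated *cores*, and only one path is kept for each nearby pair of cores (Sections 3 and 7). A *sweep* builds the partition so that the routes to the cores cross few pieces (Section 6). This handles a single distance scale at cost $O(\log^{3/4}k)$ (Section 8).

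Different scales are separated by *walls*, built by the same method with a larger $h$ (Section 9). Each short path at a wall is replaced by $O(\log^{3/16}k)$ single-scale paths, which gives the exponent $3/16+3/4$.

We borrow random shifts from [MPX], the goal of short routes in the contracted graph from the shortcut partitions of [CCL+], and one path per pair of clusters from spanner constructions such as [EP]. Section 5 adapts Beck's shattering argument [Beck].

## 2. Conventions and reduction

Apart from $G$, all graphs have edge lengths in $(0,1]$. The radius and diameter of a vertex set are measured in the subgraph it induces. A *unit path* is a path of length at most 1.

A *potential* is a 1-Lipschitz function $\varphi$ together with a set of *sinks*. Every other vertex $v$ has a designated neighbour $v'$, its *successor*, such that $\varphi(v)-\varphi(v')$ is the length of $vv'$. Following successors gives the *trajectory* of $v$, which ends at a sink.

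We build partitions by *freezing* disjoint connected sets, called *pieces*. The other vertices are *free*.

- A *move* goes along an edge, or between two vertices of one piece.
- A *link* is a path of free vertices. It is a unit path unless another bound is stated.
- A *chain* is a sequence of moves and links, called its *steps*.

**Heights.** By [KNZ], $G$ has a weighted minor with $O(k^4)$ vertices that preserves terminal distances exactly. So assume that $G$ is simple and has $O(k^4)$ vertices.

Let $D$ be the distance to $K$, also defined at interior points of edges. Subdivide each edge at the maximum of $D$, so that $D$ has slope $\pm1$ along every edge. Rescale so that $D>1$ at all non-terminal vertices. Then subdivide wherever $\ln D$ is a nonnegative integer. A minor on $K$ of the subdivision is a minor of $G$.

Delete the terminals. Give each remaining vertex the *height* $y=\ln D$, and give an edge $uv$ the new length $|y(u)-y(v)|$. Call this graph $\Gamma$. Then $y$ is a potential on $\Gamma$. Its sinks are the vertices of height 0, and each of these is adjacent in $G$ to a terminal.

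A height interval of constant length contains $k^{O(1)}$ vertices. Choose a sufficiently large sixteenth power $L=O(\log k)$ so that all intervals used below contain at most $2^L$ vertices. Put $H=L^{15/16}$. The *weight* of a step starting at $v$ is $e^{y(v)}$.

**Proposition 2.** $\Gamma$ has a partition into pieces of diameter $O(1)$ such that:

1. The ends of every unit path are joined by $O(H)$ moves, all at heights within $O(1)$ of that path.
2. Every vertex $x$ is joined to height 0 by moves of total weight $O(e^{y(x)})$.

*Proof of Theorem 1.* Give each piece the weight $\max e^y$ over its vertices. In the adjacency graph of the pieces, take a shortest-path forest towards the pieces that meet height 0. Attach each root to an adjacent terminal and contract.

This gives a minor $G'$ and assigns a terminal $\pi(x)$ to every vertex. The $G$-diameter of a piece and its incident edges is at most a constant times its weight. Property 2 therefore gives $d_G(x,\pi(x))=O(e^{y(x)})$. So a move costs $O(1)$ times its weight in $G'$.

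It suffices to treat terminals $s,t$ whose shortest path has no other terminal. Remove its first and last edges, which have length 1 in $G$ and cost $O(1)$ in $G'$. Cut the rest into subpaths of $\Gamma$-length in $(1,2]$, with possibly one shorter subpath at the end.

By property 1, a subpath starting at $x$ costs $O(He^{y(x)})$ in $G'$. Its $G$-length is $\Omega(e^{y(x)})$, unless it is the last one, in which case $y(x)\le2$. Summing gives $d_{G'}(s,t)=O(H)\,d_G(s,t)$. ∎

**Constants.** All constants are absolute, but their order matters. First come the piece diameters and the constants $\tau,\rho$ of Sections 5 and 6. Next comes the wall spacing $W$. In each use of the sweep we then fix a range bound $\Lambda$, a separation $c$, and a rate $A$, in that order.

Throughout, $h\in\{L^{3/4},H\}$ and $m=L/h$.

## 3. Cores

**Lemma 3.** Let $F$ have $n\le2^L$ vertices, and let $c\ge1$. There are connected sets of radius at most $m^2$, called *cores*, at pairwise distance greater than $c$. There is also a potential $\psi$ with values in $[0,O(cm)]$ whose sinks lie in cores. They have the following property.

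For every vertex $x$ and integer $s\ge0$, at most $2^{O(h)+sh/m}$ cores contain a sink $z$ that can be reached from $x$ by a walk of length at most $s$ on which $\psi\ge\psi(z)-c$.

*Proof.* Put $\lambda=h/m$. We construct $V(F)=V_0\supseteq V_1\supseteq\cdots$ such that
$$|B_{F[V_j]}(x,r)|\le2^{L-jh+\lambda r}\qquad(x\in V_j,\ r=0,1,\dots).\tag{1}$$
In particular, $V_{m+1}$ is empty.

Given $V_j$, for each $r=0,\dots,m^2$ perform
$$\left\lceil10Ln/2^{L-(j+1)h+\lambda r}\right\rceil$$
trials. A trial picks a uniform vertex of $F$. If it has not been deleted, its ball of radius $r$ in the remaining graph becomes a core of *rank* $j$. We then delete every vertex within $F$-distance $c$ of that core. Let $V_{j+1}$ be what remains after all the trials.

Suppose $(x,r)$ violates (1) for $j+1$, with $r\le m^2$. Then every trial of radius $r$ missed the current $r$-ball around $x$, although that ball always had more than $2^{L-(j+1)h+\lambda r}$ vertices. This has probability at most $e^{-10L}$. If there is no such violation, (1) also holds for larger $r$, since $\lambda m^2=L$.

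A core of rank $j$ that was created with radius $r$ and meets $B_{F[V_j]}(x,s)$ comes from a trial in $B_{F[V_j]}(x,r+s)$. By (1), the expected number of such trials is at most $11L2^{h+\lambda s}$. By Chernoff's bound, the number exceeds six times this with probability at most $2^{-66L}$.

Take a union bound over $x$ and over $r,s\le m^2$. We obtain an outcome in which (1) holds and at most $2^{O(h)+\lambda s}$ cores of rank $j$ meet any $B_{F[V_j]}(x,s)$. For $s>m^2$ this last bound is trivial.

Define
$$\psi(x)=\min_Q\,\bigl(3c\cdot\operatorname{rank}(Q)+d_F(x,Q)\bigr).$$
The sinks are the vertices $z$ of a core $Q$ with $\psi(z)=3c\cdot\operatorname{rank}(Q)$. Every other vertex has a successor on a shortest path to a minimizing core.

A vertex outside $V_j$ has $\psi\le3cj-2c$. So a walk as in the statement that ends in a core of rank $j$ lies in $V_j$. Sum the bound above over $j$. ∎

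## 4. Cutting a graph into cells

We are given a graph, $p$ vertex sets called *targets*, and a radius $r\ge1$. We are also given short paths called *specks*. Each speck has a base point on it and a *grade*, 1 or 2. Put $h_1=H$ and $h_2=h$. A speck of grade $a$ has length at most $1/h_a$.

**Sites.** Put $r_i=10^{4i}r$. For each vertex $x$ there is an $i\le p$ such that every target within distance $r_{i+1}$ of $x$ is within distance $r_i$. The least such $i$ is the *scale* of $x$. Among the vertices of scale $i$, choose a maximal set $N_i$ with pairwise distances greater than $10r_i$. Its members are *sites*.

For each speck and each $i$, take a site of $N_i$ nearest to the base point. If it is within distance $100r_i$, mark it with the speck's grade. The grade of a site is its largest mark, or 0 if it has none. Its *class* is the pair (scale, grade), ordered lexicographically.

**Shifts.** Let $A$ be a large integer constant, and put $\mu_a=Ah_a$. Each site $z$ of grade $a\ge1$ independently draws an integer $\xi_z\ge0$ with $\Pr[\xi_z=j]=2^{-j-1}$. Its *shift* is $\xi_z/\mu_a$. Sites of grade 0 have shift 0. A site of class $(i,a)$ gets
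$$w(z)=10(1+a)r_i+\text{shift}.$$

Assign each vertex $v$ to the site maximizing the *value* $w(z)-d(z,v)$, breaking ties by a fixed order. Each Voronoi region contains the shortest paths from its vertices to its site.

**Lemma 4.** Whenever all shifts are at most 1, the regions can be merged into connected *cells* such that:

1. Every cell has diameter at most $\Delta(p,r):=400r_p$.
2. A cell within distance $r$ of a target meets that target.

Moreover, for any $q$ specks of the same grade there is a random variable $\nu$ that bounds the number of cells they meet whenever all shifts are at most 1. It depends only on the $\xi_z$ within distance $32r_p$ of their base points, and
$$\mathbb E\,e^{\varepsilon\nu}\le e^{Cq},$$
where $\varepsilon,C>0$ depend only on $A$ and $p$.

*Proof.* The winning value at every vertex is nonnegative. So a region of scale $i$ has radius at most $31r_i$.

Let $z\in N_i$ have a nonempty region. On $B(z,r_i)$ its value is at least $w(z)-r_i\ge9r_i$. This beats every site of lower scale. It also beats every other site of scale $i$ whose grade is no larger, since such a site is more than $9r_i$ away.

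Hence either the region contains $B(z,r_i)$, or it is adjacent to a region of higher class. In the second case, merge it into one such region.

Each resulting cell has a root site $z$, say of scale $i$, and contains $B(z,r_i)$. There are three classes per scale. So every vertex of the cell is joined to $z$, inside the cell, by a path of length at most $\sum_{j\le i}3\cdot63r_j\le200r_i$. This proves 1.

A target within $r$ of the cell is within $201r_i\le r_{i+1}$ of $z$, and hence within $r_i$. This proves 2.

Now let $z\in N_i$ win a vertex $v$ of a speck of grade $a$ with base point $x$. Then $d(x,z)\le32r_i$. The site of $N_i$ marked by this speck is at most 2 farther from $v$ than $z$ is. It would beat $z$ if $z$ had grade less than $a$. So $z$ has grade at least $a$.

Fix a class $(i,a')$ with $a'\ge a$. For a site $z$ of this class within $32r_i$ of a base point $x$, define the *score*
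$$s_x(z)=\xi_z-\lfloor\mu_{a'}d(x,z)\rfloor .$$
Let $s_x^*$ be the largest score at $x$, and put $t=2A+2$. Call $z$ a *candidate* if $s_x(z)>s_x^*-t$ for some base point $x$. The specks have length at most $A/\mu_{a'}$, so every site of this class that wins one of their vertices is a candidate.

Given an outcome $\xi$ and a subset $J$ of its candidates, add $t$ to $\xi_z$ for all $z\in J$. This multiplies the probability of the outcome by $2^{-t|J|}$. Each $s_x^*$ rises by an integer in $[0,t]$.

The new outcome and these $q$ integers determine the old maxima. They then determine $J$, as the set of sites with a new score above an old maximum. Thus each outcome arises from at most $(t+1)^q$ pairs $(\xi,J)$, and
$$\mathbb E\,(1+2^{-t})^{\#\text{candidates}}\le(t+1)^q.$$
The classes use independent variables. Let $\nu$ be the total number of candidates. ∎

## 5. Choosing the shifts

An *itinerary* of a unit path is a subsequence of its vertices, called *entries*, that contains both ends. Consecutive entries must be consecutive on the path or lie in one piece. A *run* is a maximal block of free entries, so it is a subpath.

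When a piece is frozen, we delete the entries strictly between its first and last entries. Once no runs remain, consecutive entries are joined by moves.

We work in an initially free graph $F$ with at most $2^L$ vertices, and we track two kinds of unit paths.

- *New* paths lie in $F$. They are registered during the construction, and each is a single run when registered.
- *Old* paths are given in advance and may leave $F$. Each has $O(H)$ initial runs in $F$. Its other runs are disjoint from $F$.

The construction has $O(\sqrt L)$ *rounds*, each belonging to a *stage* in $\{0,\dots,4\}$. A round chooses a subgraph and targets, and *submits* some runs lying in that subgraph. It applies Lemma 4 and freezes some free cells, which must meet no unsubmitted run. These choices may depend on earlier rounds.

Submitted runs are split into specks, of grade 2 for new paths and grade 1 for old paths. A run of length $\ell$ needs at most $1+\ell h_a$ specks.

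In all our rounds, $100r_p$ is at most an absolute constant $\rho_0$. Put $\rho=10\rho_0$. We require the following, whatever the shifts in $[0,1]$.

- **(R1)** Each vertex of a path is submitted at most once per stage. Each end of a submitted run is an end of an initial run, or is next to an entry frozen in a lower stage.
- **(R2)** Each new path is submitted in $O(1)$ rounds.
- **(R3)** Each $\rho$-ball of $F$ meets at most $2^{O(h)}$ new paths, and the initial runs of at most $2^{O(H)}$ old paths. The implied constants do not depend on $A$.

**Lemma 5.** The shifts can be chosen in $[0,1]$ so that, summed over all rounds, the submitted runs of each new path meet $O(h)$ cells and those of each old path meet $O(H)$ cells.

We use the following form of the local lemma [HSS, Section 2]. Suppose that, for every bad event, the bad events sharing a variable with it have total probability at most $1/100$. Then all bad events can be avoided. Conditioning on this multiplies the expectation of a nonnegative function by at most $\prod_E(1-2\Pr E)^{-1}$, where $E$ ranges over the bad events sharing a variable with the function.

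*Proof.* For a path $P$ with $q$ specks in a round, put
$$Y_P=\max(0,\varepsilon\nu-Cq),\qquad\text{so that}\qquad\mathbb E\,e^{Y_P}\le2.$$
The bad events are that a shift exceeds 1, that $Y_P>Ah$ for a new path, and that $Y_P>AH$ for an old path. An event belonging to grade $a$ has probability at most $2^{1-Ah_a}$.

*Counting specks.* A frozen cell leaves at most two entries in an itinerary. So (R1) gives, for a path of grade $a$,
$$\sum_{\text{stage }s}q\ \le\ O(h_a)+2\sum_{\text{stages}<s}\nu.\tag{2}$$
While bad events are avoided, induction on $s$ gives $q=O(H\sqrt L)\le L^2$ in every round.

By (R3), a bad event therefore shares variables with at most $2^{O(h_a)}$ bad events of grade $a$. For large $A$, their total probability is at most $2^{-h}$. So bad events can be avoided in every round. For new paths, (R2) and (2) then give the claim by induction on $s$.

An old path may be submitted in many rounds. By (2), it is enough to make the sum of its $Y_P$ in each stage $O(H)$. This takes the rest of the proof.

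*Clusters.* An *item* is a pair (old path, stage). Its *load* is the sum of its $Y_P$ so far in that stage. Join two items if their initial runs are within distance $5\rho_0$ in $F$. This graph has $2^{O(L)}$ vertices and maximum degree $d=2^{O(H)}$. Nonadjacent items use disjoint variables. Two items sharing variables with one bad event are at distance at most 2.

An item is *dangerous* once its load exceeds $BH$, for a large constant $B$. A *cluster* is a component of the dangerous items when those at distance at most 2 are joined.

In each round, make $L^2$ independent copies of the variables used by each cluster. A bad event involves at most one cluster, so it has at most $L^2$ versions. Sample all variables, conditioned on avoiding all versions. The local lemma applies because $L^22^{-h}\le1/100$. The conditioning costs at most a factor 2 for each factor $e^{Y_P}$ in a product.

Each cluster then selects the copy that minimizes its new value of $\sum e^{\text{load}}$.

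*Cluster sums grow slowly.* Let $R_j$ be the factor by which copy $j$ would multiply this sum. It is a convex combination of variables $e^{Y_P}$. Expanding the product gives $\mathbb E\prod_jR_j\le4^{L^2}$. Hence $\min_jR_j>8$ has probability at most $2^{-L^2}$. With probability at least $3/4$, this never happens for any cluster in any round.

*Clusters are small.* Let $I$ be a set of pairwise nonadjacent items. Bound each selected $e^{Y_P}$ by the sum over its versions. Given the past, a round multiplies $\prod_Ie^{\text{load}}$ by at most $(4L^2)^{|I|}$ in expectation. Since $\sqrt L\log L=o(H)$, all of $I$ becomes dangerous with probability at most $e^{-(B-1)H|I|}$.

A cluster with more than $(d+1)L$ items contains, by greedy selection, such a set $I$ of size $L$ that is connected under distance at most 3. There are $2^{O(HL)}$ such sets. For large $B$, with probability at least $3/4$ every cluster has at most $(d+1)L$ items.

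Take an outcome with both properties. An item has load at most $(A+B)H$ when it becomes dangerous, and clusters never split. So every final cluster satisfies
$$\sum e^{\text{load}}\le(d+1)L\cdot e^{(A+B)H}\cdot8^{O(\sqrt L)}=e^{O(H)}.\qquad∎$$

## 6. The sweep

We first record how targets preserve chains. Fix a goal set $Z$ and a vertex set called the *territory*. Call a chain *admissible* if it stays in the territory and its links have length at most $r$. Let $Z^i$ be the set of free vertices with an admissible chain of at most $i$ steps to $Z$.

**Lemma 6.** Apply Lemma 4, with radius $r$, to a free induced subgraph containing the free part of the territory. Include $Z^0,\dots,Z^t$ among the targets, and freeze any of the cells.

A vertex that had an admissible chain of $t$ steps to $Z$ now has one of at most $3t$ steps. If all cells are frozen, it consists of moves only.

*Proof.* Use induction on $t$. Keep the first step if it is a move, or a link that is still free. Otherwise follow the link into the first new piece it meets. That piece is within distance $r$ of $Z^{t-1}$, so it meets $Z^{t-1}$. Move there and continue. ∎

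### Setting

Define
$$\Delta_1=\Delta(0,1),\qquad\Delta_2=\Delta(1,\Delta_1),\qquad\kappa=10(\Delta_1+\Delta_2),$$
$$\sigma=100\kappa,\qquad\tau=10\sigma,\qquad\Delta_3=\Delta(16,2\tau).$$

The sweep runs on a graph with two potentials $y$ and $\psi$. The values of $y$ lie in an interval of constant length $\Lambda$.

We allow $\psi$ to have *leaps*, which are successor steps $v\to v'$ that need not be edges. A leap must decrease $\psi$ and satisfy $\psi(v)-\psi(v')\ge|y(v)-y(v')|$. Between two leaps of a trajectory, $\psi$ must drop by at least $\tau$. In chains concerning $\psi$, a leap temporarily counts as a move.

Put $f=y+\psi$ and $g=y-\psi$. These coordinates are monotone for both potentials:

- Along a $\psi$-trajectory, $f$ does not increase and $g$ does not decrease.
- Along a $y$-trajectory, neither $f$ nor $g$ increases.

Both functions are 2-Lipschitz. So they vary by less than $\kappa$ on two adjacent cells of diameter at most $\max(\Delta_1,\Delta_2)$.

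Starting from an empty set, the sweep constructs sets $U_b$ with
$$\{f\le b\tau\}\subseteq U_b\subseteq\{f\le b\tau+\kappa\}.$$
*Phase* $b$ constructs $U_{b+1}$ and freezes only vertices of $U_{b+1}\setminus U_b$. A *$b$-outlet* of a potential is a vertex outside $U_b$ that is a sink or has its successor in $U_b$.

In a *full sweep*, every multiple of $\sigma$ is a *level*, and each phase has the four stages below. In a *partial sweep*, the only level of phase $b$ is $-b\tau$, and stage 4 is omitted.

### Stage 1: the fence

Cut the whole graph into cells, with no targets. Submit the runs that meet $\{(b+1)\tau<f\le(b+1)\tau+\kappa\}$.

Let $X=\{f\le(b+1)\tau\}$, and let $X^+$ be the union of the cells meeting $X$. Freeze the other cells adjacent to $X^+$. They form a *fence*. Let $U_{b+1}$ be $X^+$ together with this fence.

The *strip* is $S=X^+\setminus U_b$. All its outside neighbours lie in this fence or the previous one.

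For either potential, the *descent* of $v\in S$ first goes to $X$ inside the cell of $v$, if necessary. It then follows the trajectory until it reaches a $b$-outlet. The descent stays in $S$.

On a part of a descent where $g$ varies by at most $2\sigma$, both potentials vary by less than $\tau$. Such a part therefore consists of at most one leap and at most two paths of length at most $2\tau$.

### Stage 2: the borders

Submit all runs in $S$. Cut $S$ into cells with target $S\cap X$ and radius $\Delta_1$, so that every cell meets $X$. For a level $a$, define
$$\mathrm{High}_a=S\cap X\cap\{g\ge a+\sigma/8\},\qquad\mathrm{Low}_a=S\cap X\cap\{g\le a-\sigma/8\},$$
$$\mathrm{Mid}_a=S\cap\{|g-a|\le1\},\qquad S_a=S\cap\{|g-a|<\sigma/2\}.$$

A cell is *high* if it meets $\mathrm{High}_a$. A *high border* is a cell that is not high but is adjacent to a high cell. On a high border, $|g-a-\sigma/8|\le\kappa$. Define low cells and low borders in the same way.

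Let $M_a$ be the union of the cells of none of these four kinds. It contains $\mathrm{Mid}_a$, and its outside neighbours in $S$ lie in borders. Both $M_a$ and the borders lie in $\{|g-a|\le\sigma/4\}$.

Freeze a border exactly when it is adjacent to a vertex of $M_a$ at distance at most $\Delta_3$ from $\mathrm{Mid}_a$, measured inside $M_a$.

We describe the goals for $\psi$. Those for $y$ are obtained by replacing $g$ with $-g$, exchanging high and low, and forbidding leaps. Let $Z_a$ consist of the vertices of $S$ that are $b$-outlets, lie in $\mathrm{High}_a$, or have their successor in $\mathrm{High}_a$.

Every vertex of $\mathrm{Mid}_a$ now has a chain to $Z_a$ inside $S_a$, with at most 7 steps and links of length at most $2\tau$. To see this, follow its descent. By monotonicity the descent meets no low border. If it meets a frozen high border before reaching $Z_a$, cross that border to a high cell and walk inside that cell to $\mathrm{High}_a$.

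### Stage 3: the plugs

Submit the runs in $S$ that meet some $\{|g-a|\le\sigma/4\}$. In one round, cut the disjoint union of the free parts of the sets $S_a$. Use radius $2\tau$. In each $S_a$, use the targets of Lemma 6 with $t=7$ for both potentials, which makes 16 targets.

Freeze the cells that meet some $\mathrm{Mid}_a$. They have diameter at most $\Delta_3$, so they lie in $M_a$. Otherwise a path inside such a cell would enter a frozen border.

These cells and the frozen borders form *plug* $a$. The plug is disjoint from $\mathrm{High}_a\cup\mathrm{Low}_a$.

Every piece of plug $a$ has a chain to $Z_a$ inside $S_a$. From a frozen border, walk inside $M_a$ to the first piece of stage 3. From a piece of stage 3, move to $\mathrm{Mid}_a$ and use Lemma 6.

It follows that:

> $(*)$ Every $v\in S$ with $a\le g(v)<a+\sigma$, where $a\in\sigma\mathbb Z$, has a chain to $Z_{a+\sigma}$ in the territory $S\cap\{a-\sigma/2<g<a+3\sigma/2\}$. Its number of steps and its link lengths are bounded independently of $\Lambda$.

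Indeed, follow the descent of $v$ until it reaches the goal or meets a plug. If it meets plug $a+\sigma$, use that plug's chain. If it meets plug $a$, use that plug's chain to reach $Z_a$. Unless we are already at the goal, we are then in $\mathrm{High}_a$, or get there in one step. The trajectory from there stays in $\mathrm{High}_a$, so it never meets plug $a$ again.

### Stage 4: filling the strip

Submit all remaining runs in $S$, cut the free part of $S$, and freeze every cell.

All sets $\mathrm{Mid}_a$ are frozen, so each free component lies between two consecutive levels. It therefore meets at most three territories of $(*)$ for each potential. In each component, use the targets of Lemma 6 for the corresponding goals. The number of targets and the radius do not depend on $\Lambda$.

### What the sweep achieves

**Lemma 7.** The sweep satisfies (R1) and (R2). After phase $b$, every $x\in U_{b+1}\setminus U_b$ has:

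1. an *exit chain* of $O(1)$ steps, inside $U_{b+1}\setminus U_b$, to a $b$-outlet of $\psi$;
2. a chain of $O(1)$ steps, without leaps, to a $y$-sink $z$ with $y(z)\le y(x)+\tau$.

In a full sweep these chains consist of moves only. The implied constants depend only on $\Lambda$.

*Proof.* Within one stage, different phases submit disjoint sets of vertices. When a run is submitted, the pieces adjacent to it come from lower stages. This gives (R1). On a new path $f$ varies by at most 2, which gives (R2).

If $x$ is in the fence, first cross into $S$. Then apply $(*)$ repeatedly. Each application ends at an outlet or, after at most one more step, increases $\lfloor g/\sigma\rfloor$. On $S$, the function $g=2y-f$ has bounded range. This proves 1.

The same argument for $y$ reaches a $b$-outlet with $g\le g(x)+2\sigma$. Unless it is a sink, pass to its successor and repeat. The outlet $z$ reached after $i$ such passages satisfies
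$$f(z)\le f(x)+\tau+\kappa-i\tau,\qquad g(z)\le g(x)+2\sigma(i+1).$$
Hence $y(z)\le y(x)+\tau-4\sigma i$. The range of $y$ is bounded, so we reach a sink with $i=O(1)$. ∎

## 7. Keeping few paths

Let $F_0$ carry the cores and the potential $\psi$ of Lemma 3. We sweep either $F_0$ or an induced subgraph of it. In a subgraph, the $\psi$-trajectories are the original ones, with some segments replaced by leaps and possibly stopped early.

**Labels.** The *label* of a $\psi$-sink is the core in which its original trajectory ends. For any other $b$-outlet, pass to its successor and follow that vertex's exit chain, which was fixed in an earlier phase. Take the label of the outlet reached. Thus all $b$-outlets have labels before phase $b$ begins.

**Bridges.** Let $\ell$ be a large constant depending only on $\Lambda$. A *$b$-bridge* joins two $b$-outlets by at most $\ell$ steps outside $U_b$. Each step is a unit path, or a leap, taken in either direction, along which $\psi$ changes by at most $\ell$.

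Before phase $b$, consider each pair of cores that label the ends of some $b$-bridge. Choose one such bridge for the pair, and register its unit paths as new paths.

**Lemma 8.** If $c$ is large enough in terms of $\Lambda$, the new paths satisfy (R3). The ends of every unit path in the swept graph are joined by a route consisting of:

- $O(m)$ exit chains and successor steps, taken in either direction;
- two passages between sinks with the same label;
- one chosen bridge.

*Proof.* Let $P$ be a unit path, and let $b$ be largest with $P\cap U_b=\emptyset$. Then $P\subseteq U_{b+2}$. From each end of $P$, at most two exit chains and one successor step lead to a $b$-outlet.

All these steps lie in $U_{b+2}\setminus U_b$, where $\psi$ has bounded range. Expand the moves inside pieces into paths. Together with $P$ we obtain a $b$-bridge. So a bridge with the same two labels was chosen.

From each of the four outlets involved, follow the definition of its label to a sink. This passes through $O(m)$ phases, and it gives the route.

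For (R3), suppose a chosen bridge meets $B(w,\rho)$. Its ends are within distance $\rho+\ell^2$ of $w$ in $F_0$. Go from $w$ to one end and follow the definition of its label. Expand moves and leaps, and finish along the original trajectory. This gives a walk in $F_0$ to an original sink $z$ in the labelling core.

The walk contains $O(m)$ exit chains, each of length $O(1)$. On its successor steps and final trajectory, $\psi$ decreases at unit rate. So it has length $O(m)$.

An exit chain of phase $a$ lies in $\{f>a\tau\}$. The sink of the sweep that is eventually reached lies in $U_{a+1}$. Since $y$ has range $\Lambda$, the whole walk satisfies $\psi\ge\psi(z)-C'$, where $C'$ depends only on $\Lambda$.

Take $c\ge C'$. By Lemma 3, only $2^{O(h)}$ labels can occur. Each pair of labels contributes at most $\ell$ paths per phase, which proves (R3). ∎

## 8. A single scale

**Proposition 9.** Let $F$ have at most $2^L$ vertices and a potential $y$ of constant range $\Lambda$. Suppose it is given with old paths satisfying (R3). Then $F$ has a partition into pieces of diameter $O(1)$ such that:

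1. The ends of every unit path are joined by $O(L^{3/4})$ moves.
2. Every $x$ is joined by $O(1)$ moves to a $y$-sink $z$ with $y(z)\le y(x)+3\tau$.
3. The itinerary of every old path has $O(H)$ entries in $F$.

*Proof.* Take $h=L^{3/4}$, so that $m^3=h$, and apply Lemma 3 with a large $c$. For a core $Q$, let $Q'$ be the union of the $y$-trajectories starting in $Q$.

*Stage 0.* Cut $F$ into cells with no targets, submitting all runs. The *zone* $\Omega_Q$ is the union of the cells meeting $Q'$. Freeze the other cells adjacent to it, and let $\widehat\Omega_Q$ be the zone together with these cells.

Each zone is connected and has radius $O(m^2)$. For large $c$, distinct sets $\widehat\Omega_Q$ are more than $\tau+2$ apart. Call the rest of $F$ the *outside*.

*Potentials in a zone.* Replace $\psi$ by the distance, inside the zone, from the centre of $Q$. Replace $y$ by
$$y_Q(x)=\min\{y(z)+d_{\Omega_Q}(x,z):z\in\Omega_Q\text{ is a }y\text{-sink}\}.$$
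Going inside a cell to $Q'$ and then along a trajectory shows that $y\le y_Q\le y+2\Delta_1$.

*Potentials outside.* Keep $y$ and $\psi$. A vertex whose $y$-successor lies in some $\widehat\Omega_Q$ becomes a $y$-sink.

Suppose the $\psi$-successor of $v$ lies in $\widehat\Omega_Q$. If the trajectory ends in $\widehat\Omega_Q$, then $v$ becomes a $\psi$-sink with label $Q$. Otherwise $v$ leaps to the vertex following the trajectory's last visit to $\widehat\Omega_Q$. These leaps meet the requirements of Section 6.

Run a full sweep on the disjoint union of the zones and the outside, registering bridges on the outside only. There are $O(m^2)=O(\sqrt L)$ rounds. Choose the shifts by Lemma 5. This gives property 3.

Every vertex of a zone reaches the centre by $O(m^2)$ exit chains. So any two vertices in or adjacent to $\widehat\Omega_Q$ are joined by $O(m^2)$ moves. This covers every leap and every passage between sinks with the same label.

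By Lemmas 5 and 8, an outside unit path therefore costs $O(m\cdot m^2+h)$ moves. Any other unit path meets just one $\widehat\Omega_Q$. Split it at its first and last visits. This proves property 1.

For property 2, use Lemma 7 in the outside. If it ends at one of the added sinks, cross into the adjacent zone and use Lemma 7 again. The total increase in $y$ is at most $2\tau+3\Delta_1+1\le3\tau$. A vertex of $\widehat\Omega_Q$ needs only the second part. ∎

## 9. Walls

Let $W$ be a multiple of 3 with $W/3\ge10\tau+2\rho$. Fix a positive multiple $y_0$ of $W$, and measure heights relative to $y_0$ in this section. The *slab* is the subgraph $\{|y|\le W/3\}$ of $\Gamma$, and the *band* is $\{|y|\le5\tau\}$.

On the slab, $y$ is a potential. Its sinks form the *bottom* $\{y=-W/3\}$.

**Proposition 10.** We can freeze pieces of diameter $O(1)$ in the band, and colour the free vertices of the slab *lower* or *upper*, as follows. Outside the band, the colour is given by the sign of $y$. With links required to be monochromatic:

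1. Every vertex has a chain of $O(1)$ steps to the bottom.
2. There is a family of unit paths, each with an itinerary having $O(H)$ frozen entries and monochromatic runs. Every $\rho$-ball of $\Gamma$ meets at most $2^{O(H)}$ of them.
3. The ends of every unit path in the slab are joined, within the slab, by $O(L^{3/16})$ moves and links together with $O(1)$ paths of this family.

*Proof.* Take $h=H$, so that $m=L^{1/16}$. Apply Lemma 3 to the slab, and run a partial sweep with bridges and no old paths. There are no leaps. By Lemma 5, every registered path has an itinerary with $O(H)$ frozen entries.

*First colouring.* In the strip of phase $b$, colour a free vertex lower if $g<-b\tau$, and upper otherwise. In this strip,
$$g+b\tau=2y-(f-b\tau),\qquad0<f-b\tau\le\tau+\kappa.$$
So its plug lies in $\{|y|\le\tau\}$, and the colour agrees with the sign of $y$ where $|y|\ge\tau$.

Unfreeze the fence cells that miss $\{|y|\le2\tau\}$, and colour their vertices by the sign of $y$. The remaining pieces lie in $\{|y|\le3\tau\}$. The sets $\mathrm{Mid}_{-b\tau}$ are frozen and different strips are nonadjacent. Hence adjacent free vertices have the same colour.

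A move inside an unfrozen cell becomes $O(1)$ links. Now consider a registered path that meets an unfrozen cell. It meets no plug and only one fence. It was submitted whole when that fence was built, so it meets $O(H)$ pieces. It therefore still has an itinerary with $O(H)$ frozen entries.

*Recolouring around the cores.* For a core $Q$, let $Q'$ be the union of the $y$-trajectories starting in $Q$. Let $\Omega_Q$ be $Q'$ together with the pieces that meet it. This set is connected, has radius $O(m^2)$, and lies within distance $O(W)$ of $Q$. For large $c$, every unit path and every expanded exit chain meets at most one such set.

Unfreeze the pieces in $\Omega_Q$. Take a shortest-path tree of $\Omega_Q$ from the centre of $Q$, and cut it into subtrees by the depth intervals $[j,j+1)$. Colour a subtree lower if it meets $\{y\le4\tau\}$, and upper otherwise. The subtrees have diameter at most 2, so colours outside the band are unchanged.

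Any two vertices of $\Omega_Q$ are now joined, through the centre, by $O(m^2)$ moves and monochromatic links.

Every vertex of $\Omega_Q$ also has a chain of $O(1)$ steps to the bottom. If it lies above height $4\tau$, it belongs to $Q'$. Follow its trajectory to the first lower vertex, and then go inside that vertex's subtree to height at most $4\tau$. From a vertex of height at most $4\tau$, enter $Q'$ through its former piece if necessary, and follow a trajectory. This last part is entirely lower.

*The three properties.* For property 1, follow the chain of Lemma 7 until it reaches the bottom or first meets some $\Omega_Q$. In the second case continue as just described.

For property 3, start with the route of Lemma 8. If an exit chain or an itinerary visits some $\Omega_Q$, replace the part between its first and last visits by $O(m^2)$ steps. The two passages between sinks also take $O(m^2)$ steps. The total is $O(m^3)=O(L^{3/16})$, apart from what remains of the registered paths.

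What remains of a registered path is the whole path, or a prefix and a suffix. Their itineraries avoid every $\Omega_Q$, so they are still valid and their runs are monochromatic. Those that miss the band are links. Those that meet the band form the family.

A $\rho$-ball of $\Gamma$ that meets a path of the family lies in the slab. So property 2 follows from (R3). ∎

## 10. Proof of Proposition 2

Apply Proposition 10 at the heights $W,2W,\dots$. The slabs are disjoint. Let $F_i$ be the graph induced by the upper vertices of slab $i$, the lower vertices of slab $i+1$, and the vertices between these slabs. The graph $F_0$ starts at height 0. Heights in $F_i$ lie in $[iW-5\tau,(i+1)W+5\tau]$. From now on, a link is a unit path in one $F_i$.

With only the wall pieces frozen, let $\beta(x)$ be the least weight of a chain from $x$ to height 0. We can follow trajectories between slabs and use property 1 of Proposition 10 inside them. Summing a geometric series gives $\beta(x)=O(e^{y(x)})$.

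Put $\theta=2(3\tau+1)e^{5\tau}$. On $F_i$, define
$$\varphi(x)=\min_{z\in F_i}\bigl(\theta e^{-iW}\beta(z)+d_{F_i}(x,z)\bigr).$$
This is a potential of constant range. Its sinks are the vertices $x$ for which $z=x$ attains the minimum.

Apply Proposition 9 to $F_0,F_1,\dots$ in turn, with the potential $\varphi$. The old paths are the families of the adjacent walls, with their current itineraries. They satisfy (R3) by property 2 of Proposition 10. After this, all of $\Gamma$ is partitioned into pieces of diameter $O(1)$.

**Property 1.** A path from a wall's family has runs in at most two graphs $F_i$. So its final itinerary has $O(H)$ entries.

A unit path that misses all bands lies in one $F_i$ and costs $O(L^{3/4})$ moves. Any other unit path lies in a slab. By Propositions 9 and 10, it costs
$$O(L^{3/16})\cdot O(L^{3/4})+O(H)=O(L^{15/16})$$
moves. These stay within $O(W)$ of its height.

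**Property 2.** Let $y(x)>0$, and consider the first step of a chain attaining $\beta(x)$. If it is a move, take it. This lowers $\beta$ by $e^{y(x)}$.

Otherwise it is a link in some $F_i$, and
$$\varphi(x)\le\theta e^{-iW}\bigl(\beta(x)-e^{y(x)}\bigr)+1.$$
By Proposition 9, $O(1)$ moves lead to a sink $z$ with $\varphi(z)\le\varphi(x)+3\tau$. Therefore
$$\beta(z)\le\beta(x)-e^{y(x)}+\tfrac12e^{iW-5\tau}\le\beta(x)-\tfrac12e^{y(x)}.$$
These moves have total weight $O(e^{y(x)})$.

In both cases the weight spent is at most a constant times the decrease in $\beta$. Repeating, we reach height 0 with total weight $O(\beta(x))=O(e^{y(x)})$. This proves Proposition 2, and with it Theorem 1. ∎

**Remark.** If all heights are $O(1)$, as in the lower-bound instances of [CT, CCCZ], no walls are needed, and Proposition 9 gives distortion $O(\log^{3/4}k)$. In general, the optimal exponent now lies between $1/2$ and $15/16$.

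## References

- [Beck] J. Beck. An algorithmic approach to the Lovász local lemma I. *Random Structures & Algorithms*, 1991.
- [CCCZ] K. Chandrasekaran, C. Chekuri, Q. Chen, W. Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.
- [CCL+] H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.
- [Che] Y. K. Cheung. Steiner point removal: distant terminals don't (really) bother. SODA 2018.
- [CT] Y. Chen, Z. Tan. An $\tilde\Omega(\sqrt{\log|T|})$ lower bound for Steiner point removal. SODA 2024.
- [CZ] Q. Chen, W. Zhu. Almost tight hardness of approximation for 0-extension. arXiv:2611.33928, 2026.
- [EFN] M. Elkin, A. Filtser, O. Neiman. Terminal embeddings. arXiv:1603.02321, 2016.
- [EP] M. Elkin, D. Peleg. $(1+\epsilon,\beta)$-spanner constructions for general graphs. *SIAM J. Comput.*, 2004.
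- [Fil] A. Filtser. Steiner point removal with distortion $O(\log k)$. SODA 2018.
- [Gup] A. Gupta. Steiner points in tree metrics don't (really) help. SODA 2001.
- [HSS] B. Haeupler, B. Saha, A. Srinivasan. New constructive aspects of the Lovász local lemma. *J. ACM*, 2011. arXiv:1001.1231.
- [KKN] L. Kamma, R. Krauthgamer, H. L. Nguyen. Cutting corners cheaply, or how to remove Steiner points. *SIAM J. Comput.*, 2015.
- [KNZ] R. Krauthgamer, H. L. Nguyen, T. Zondiner. Preserving terminal distances using minors. *SIAM J. Discrete Math.*, 2014.
- [MPX] G. L. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
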